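\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\title[Tensor products detect derived equivalences]{Tensor products with truncated polynomial rings detect derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{MainTheorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Rem}[Lemma]{Remark}
\newtheorem{Notation}[Lemma]{Notation}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Irr}{\operatorname{Irr}}
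\newcommand{\proj}{\operatorname{proj}}
\newcommand{\tExt}{\widehat{\operatorname{Ext}}{}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\newcommand{\sgr}{\underline{\operatorname{gr}}\,}


\begin{document}

\begin{abstract}
Let $A$ and $B$ be finite dimensional selfinjective algebras over an algebraically closed field $K$, and let $m\geq 2$. We show that $A\otimes_KK[X]/X^m$ and $B\otimes_KK[X]/X^m$ are stably equivalent of Morita type if and only if $A$ and $B$ are derived equivalent. This determines the pairs of selfinjective algebras for which Rickard's question on tensor products has a positive answer. We also compute the centre of the principal $p$-block of $PSU(3,p^r)$ for all $p^r\geq 3$, proving a conjecture of Bouc and Zimmermann. As a consequence, their counterexample to Rickard's question extends to all these groups and to every $m$. It also extends to the Suzuki and the small Ree groups.
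\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be an algebraically closed field, and let $A$ and $B$ be finite dimensional selfinjective $K$-algebras. If $A$ and $B$ are derived equivalent, then by work of Rickard \cite{derivedfunctors} the algebras $A\otimes_KD$ and $B\otimes_KD$ are derived equivalent, and hence stably equivalent of Morita type, for every selfinjective algebra $D$. Rickard asked in \cite[Question 3.8]{recentadvances} whether stable equivalences of Morita type are themselves preserved by tensor products. Liu, Zhou and Zimmermann \cite{LZZ} gave counterexamples involving algebras which are not selfinjective.

Symmetric counterexamples were found by Bouc and Zimmermann \cite[Theorem 14]{BZ}. The principal $p$-block $B$ of $PSU(3,q)$, with $q=p^r$, is stably equivalent of Morita type to its Brauer correspondent $b$. For $q\in\{3,4,5,8\}$ they showed by computer that the centres of $B$ and $b$ differ, and deduced that the equivalence is lost after tensoring with $K[X]/X^p$. They suggested in \cite[Remark 15]{BZ} that
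\begin{equation}\label{conj}
\dim_KJ^2(Z(B))=1+\dim_KJ^2(Z(b))
\end{equation}
should hold in general, where $J$ denotes the Jacobson radical. This equality has since been checked for $q\in\{3,4,5,7,8,9\}$; see Schwabrow \cite{Schwabrow}, who records it as Conjecture 3.6. For the Ree groups ${}^2G_2(q)$, Brough and Schwabrow \cite{BS} proved that the two centres are again not isomorphic. For the Suzuki groups they are isomorphic, by a result of Cliff \cite{Cliff}.

The aim of the present paper is to show that the phenomenon found in \cite{BZ} occurs whenever it is not excluded by Rickard's theorem.

\begin{MainTheorem}
Let $A$ and $B$ be finite dimensional selfinjective algebras over an algebraically closed field $K$ of any characteristic, and let $m\geq2$. Then $A\otimes_KK[X]/X^m$ and $B\otimes_KK[X]/X^m$ are stably equivalent of Morita type if and only if $A$ and $B$ are derived equivalent.
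\end{MainTheorem}

The stable equivalence is not assumed to be compatible with the tensor factors. It follows that \emph{every} pair of selfinjective algebras which are stably equivalent of Morita type, but not derived equivalent, is a counterexample to Rickard's question. It also follows that Brou\'e's abelian defect group conjecture over $K$ is equivalent to its apparently weaker stable version.

Moreover, we give a presentation of the centre of the principal block of $PSU(3,q)$, and prove \eqref{conj}, for all $q\geq3$. We obtain infinitely many counterexamples in each positive characteristic, without machine computation. The Suzuki groups yield counterexamples which cannot be detected by the centre.

The proof of the theorem starts from Rouquier's method \cite{Rouquier} of transporting gradings along a stable equivalence. The main point is to modify the transported gradings until $A$ and $B$ lie in degree $0$ and $X$ has degree $1$ on both sides. We then recognise the perfect complexes inside the graded stable category. For related descriptions of graded stable categories by derived categories, see Yamaura \cite{Yamaura} and Lu \cite{Lu}.

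Section~\ref{background} collects the results we quote and some lemmas on graded modules. The theorem is proved in Section~\ref{criterion}, and applied to blocks in Section~\ref{examples}. Section~\ref{centre}, which is independent of the others, contains the computation of the centre.

\section{Background}\label{background}

Throughout, $K$ is algebraically closed, algebras and modules are finite dimensional over $K$, equivalences are $K$-linear, and $\otimes$ means $\otimes_K$. Modules are left modules.

\begin{Def}\cite{Broue}
Two algebras $\Lambda$ and $\Lambda'$ are \emph{stably equivalent of Morita type} if there are bimodules ${}_{\Lambda'}M_\Lambda$ and ${}_\Lambda N_{\Lambda'}$, projective on either side, such that $M\otimes_\Lambda N\simeq\Lambda'\oplus Q$ and $N\otimes_{\Lambda'}M\simeq\Lambda\oplus P$ as bimodules, with $P$ and $Q$ projective bimodules.
\end{Def}

We shall use the following three results.

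\begin{Theorem}[Rickard \cite{Morita,derivedfunctors}]\label{rickard}
Two algebras $A$ and $B$ are derived equivalent if and only if $K^b(\proj A)$ and $K^b(\proj B)$ are equivalent as triangulated categories. In this case $A\otimes D$ and $B\otimes D$ are derived equivalent for every algebra $D$. Derived equivalent selfinjective algebras are stably equivalent of Morita type.
\end{Theorem}

\begin{Theorem}[Liu \cite{Liu}]\label{liu}
If two algebras without semisimple direct factors are stably equivalent of Morita type, then there is a bijection between their indecomposable direct factors such that corresponding factors are stably equivalent of Morita type.
\end{Theorem}

Let $\Aut^0(\Lambda)$ be the identity component of the algebraic group $\Aut(\Lambda)$. We write $M_\alpha$ and ${}_\beta M$ for a bimodule whose right or left action is twisted by an automorphism. The next statement is the part we need of Rouquier's theorem on the invariance of $\operatorname{Out}^0$.

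\begin{Theorem}[Rouquier {\cite[Th\'eor\`eme 4.15]{Rouquier}}]\label{rouquier}
Let ${}_{\Lambda'}M_\Lambda$ induce a stable equivalence of Morita type between selfinjective algebras. For each $\alpha\in\Aut^0(\Lambda)$ there is $\beta\in\Aut^0(\Lambda')$ such that $M_\alpha\simeq{}_\beta M$ in the stable category of bimodules. Likewise, for each $\beta\in\Aut^0(\Lambda')$ there is such an $\alpha$.
\end{Theorem}

Let $\Gamma$ be a $\Q$-vector space, and let $\Lambda$ be a $\Gamma$-graded selfinjective algebra. The shifts of a graded module are defined by $V(\delta)_\epsilon=V_{\delta+\epsilon}$. We denote by $\sgr\Lambda$ the stable category of graded modules and maps of degree $0$. Graded modules satisfy the Krull--Schmidt theorem, and a graded module is projective if and only if the underlying ungraded module is. For graded modules $U$ and $V$, the ungraded Tate extension group
$$\tExt^n_\Lambda(U,V)=\sHom_\Lambda(\Omega^nU,V)$$
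is a graded vector space, whose component of degree $\delta$ is $\Hom_{\sgr\Lambda}(\Omega^nU,V(\delta))$. For $n\geq1$ it is the usual group $\Ext^n_\Lambda(U,V)$. If $\ell:\Gamma\to\Q$ is linear, we say that an element of degree $\delta$ has \emph{$\ell$-degree} $\ell(\delta)$.

Let $\Lambda'$ be a second such algebra. We call a graded bimodule ${}_{\Lambda'}M_\Lambda$ \emph{admissible} if it is projective on either side and $M\otimes_\Lambda-$ induces an equivalence of the ungraded stable categories.

\begin{Lemma}\label{gradedfunctor}
Let $M$ be admissible and put $F=M\otimes_\Lambda-$. Then $F$ induces degree preserving isomorphisms $\tExt^n_\Lambda(U,V)\simeq\tExt^n_{\Lambda'}(FU,FV)$, compatible with composition. It also induces a triangle equivalence $\sgr\Lambda\to\sgr\Lambda'$ commuting with the shifts.
\end{Lemma}

\begin{proof}
The functor $F$ is exact, preserves projectives and commutes with shifts. The maps on Tate extension groups preserve degrees, and they are bijective by hypothesis. So the induced triangle functor is fully faithful.

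The right adjoint $R=\Hom_{\Lambda'}(M,-)$ sends graded modules to graded modules and preserves injectives. It induces a right adjoint, hence a quasi-inverse, of $F$ on the ungraded stable categories. For graded $V$, the counit $FRV\to V$ is therefore a stable isomorphism of degree $0$. The degree $0$ component of its inverse is an inverse in $\sgr\Lambda'$. So $F$ is dense.
\end{proof}

Until the end of Section~\ref{criterion} we fix an integer $m\geq 2$ and put $C=K[X]/X^m$. The simple $C$-module is denoted by $K$.

\begin{Def}
A \emph{graded decomposition} of a graded algebra $\Lambda$ is an identification $\Lambda=A\otimes C$ for which $A$ is a graded subalgebra and $X$ is homogeneous. A \emph{degree form} for this decomposition is a linear map $\ell:\Gamma\to\Q$ such that $A$ is concentrated in $\ell$-degree $0$ and $X$ has $\ell$-degree $1$.
\end{Def}

If $X$ has degree $x$, then $\Omega K=(C/X^{m-1})(-x)$ and $\Omega^2K=K(-mx)$. Hence each $\tExt^n_C(K,K)$ is one dimensional, and for $i\in\Z$ we have
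\begin{equation}\label{degrees}
\deg\tExt^{2i}_C(K,K)=-imx,\qquad\deg\tExt^{2i+1}_C(K,K)=-(im+1)x.
\end{equation}

\begin{Lemma}\label{kunneth}
Let $\Lambda=A\otimes C$ be a graded decomposition with $A$ selfinjective. Let $P,P',W,W'$ be graded $A$-modules, with $P$ and $P'$ projective. There are degree preserving isomorphisms, compatible with composition for $n=0$,
\begin{align*}
\tExt^n_\Lambda(P\otimes K,P'\otimes K)&\simeq\Hom_A(P,P')\otimes\tExt^n_C(K,K),\\
\tExt^n_\Lambda(W\otimes C,W'\otimes C)&\simeq\tExt^n_A(W,W')\otimes C.
\end{align*}
\end{Lemma}

\begin{proof}
Tensor a complete resolution of $K$ over $C$ with $P$, respectively a complete resolution of $W$ over $A$ with $C$. The results are complete resolutions over $\Lambda$, and they give the formulas.
\end{proof}

The following criterion for a module to be induced will be applied twice.

\begin{Lemma}\label{induced}
Let $\Lambda=B\otimes C$ be a graded decomposition which has a degree form $\ell$, and let $x$ be the degree of $X$. Let $V$ be a graded $\Lambda$-module such that
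$$\Ext^1_\Lambda(V,V)_{-ix}=0\quad\text{for }1\leq i\leq m-1.$$
Then $V\simeq W\otimes C$ for a graded $B$-module $W$.
\end{Lemma}

\begin{proof}
Let $\xi$ be the action of $X$ on $V$. For $\zeta\in K^\times$, let $V^\zeta$ be the $B$-module $V$ with $X$ acting by $\zeta\xi$. As $K^\times$ is divisible, there is a homomorphism $\theta:\Q\to K^\times$ with $\theta(1)=\zeta$. Multiplication by $\theta(\ell(\delta))$ on $V_\delta$ is an isomorphism of graded $\Lambda$-modules $V\simeq V^\zeta$.

Let $\zeta_1=1,\zeta_2,\dots,\zeta_m$ be the roots of $Y^m-1$, counted with multiplicity. On $V[X]=V\otimes K[X]$ we let $X$ act on the second factor and $\xi$ on the first. Each $X-\zeta_j\xi$ is an injective endomorphism of degree $x$ of the $B[X]$-module $V[X]$, with cokernel $V^{\zeta_j}$. Moreover
$$\prod_{j=1}^m(X-\zeta_j\xi)=X^m-\xi^m=X^m.$$
The images of the partial products thus give a filtration of $V\otimes C=V[X]/X^mV[X]$ with successive quotients $V^{\zeta_{i+1}}(-ix)\simeq V(-ix)$, for $0\leq i\leq m-1$. The top quotient is $V$. By hypothesis $V$ has no nonsplit graded extension by any of the other quotients. Hence $V$ is a direct summand of $V\otimes C$.

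Finally, let $W$ be an indecomposable graded $B$-module. The ring of endomorphisms of degree $0$ of $W\otimes C$ is $\bigoplus_{i=0}^{m-1}\operatorname{End}_B(W)_{-ix}X^i$. The terms with $i>0$ form a nilpotent ideal with local quotient, so $W\otimes C$ is indecomposable. The statement follows from the Krull--Schmidt theorem.
\end{proof}

\section{The Criterion}\label{criterion}

Let $A$ and $B$ be indecomposable selfinjective algebras, and put $\Lambda=A\otimes C$ and $\Lambda'=B\otimes C$. We first make a stable equivalence between $\Lambda$ and $\Lambda'$ homogeneous for gradings which are as fine as possible.

\begin{Prop}\label{torus}
Suppose that $\Lambda$ and $\Lambda'$ are stably equivalent of Morita type. Then there are a $\Q$-vector space $\Gamma$, $\Gamma$-gradings on $\Lambda$ and $\Lambda'$, and an admissible bimodule ${}_{\Lambda'}M_\Lambda$, such that the following hold.
\begin{enumerate}
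\item The algebras $\Lambda$ and $\Lambda'$ have graded decompositions whose first factors are isomorphic to $A$ and to $B$ respectively.
\item Every graded decomposition of $\Lambda$ or of $\Lambda'$ has a degree form.
\end{enumerate}
\end{Prop}

\begin{proof}
Take a bimodule inducing the equivalence, and let $M$ be obtained from it by removing all projective bimodule summands. The stable isomorphisms of Theorem~\ref{rouquier} then yield isomorphisms of bimodules $M_\alpha\simeq{}_\beta M$. Let $\cG$ be the closed subgroup of $\Aut(\Lambda')\times\Aut(\Lambda)\times GL(M)$ consisting of the triples $(\beta,\alpha,f)$ such that
$$f(bva)=\beta(b)f(v)\alpha(a)\quad\text{for all }b\in\Lambda',\ v\in M,\ a\in\Lambda.$$
Its identity component $\cG^0$ maps onto $\Aut^0(\Lambda)$ and onto $\Aut^0(\Lambda')$. Let $T$ be a maximal torus of $\cG^0$. Its images $T_\Lambda$ and $T_{\Lambda'}$ in these two groups are maximal tori \cite[11.14]{Borel}. Let $X^*(T)$ be the character group of $T$, and put $\Gamma=X^*(T)\otimes_\Z\Q$. The weight spaces of $T$ define $\Gamma$-gradings on $\Lambda$, $\Lambda'$ and $M$, and $M$ is admissible. By symmetry it suffices to prove (1) and (2) for $\Lambda$.

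A decomposition $\Lambda=A\otimes C$ defines a one-parameter subgroup $\sigma$ of $\Aut^0(\Lambda)$, where $\sigma(t)$ is the identity on $A$ and sends $X$ to $tX$. Maximal tori are conjugate. So, after applying an automorphism of $\Lambda$ to the decomposition, we may suppose that $\sigma$ takes values in $T_\Lambda$. Then $T$ stabilises the weight spaces $A$ and $AX$ of $\sigma$, and hence also $Z(\Lambda)\cap AX=Z(A)X$. This last space is thus spanned by homogeneous elements. Since $Z(A)$ is local, one of them is of the form $zX$ with $z$ a unit of $Z(A)$. Replacing $X$ by $zX$ proves (1).

The one-parameter subgroup $\sigma$ attached to any graded decomposition commutes with $T_\Lambda$. By maximality it takes values in $T_\Lambda$, and so it defines a homomorphism $X^*(T_\Lambda)\to\Z$. As $X^*(T_\Lambda)$ embeds in $X^*(T)$, this extends to a linear map $\Gamma\to\Q$, which is a degree form.
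\end{proof}

The \emph{standard gradings} of $\Lambda$ and $\Lambda'$ are the $\Q$-gradings with $A$ and $B$ in degree $0$ and $X$ in degree $1$.

\begin{Prop}\label{standard}
Suppose that $A$ is basic and $A\neq K$. If $\Lambda$ and $\Lambda'$ are stably equivalent of Morita type, then there is an admissible bimodule for the standard gradings.
\end{Prop}

\begin{proof}
Choose gradings, a bimodule $M$ and graded decompositions as in Proposition~\ref{torus}, and identify the first factors with $A$ and $B$. Let $x_A$ and $x_B$ be the degrees of $X$ in $\Lambda$ and in $\Lambda'$, and let $\ell_A$ and $\ell_B$ be degree forms. Put $F=M\otimes_\Lambda-$. We use Lemmas~\ref{gradedfunctor} and~\ref{kunneth} throughout.

\smallskip
\emph{Step 1. We may suppose that $\ell_A(x_B)>0$.}
Assume that $\ell_A(x_B)\leq0$, and put $V=F(A\otimes K)$. By \eqref{degrees}, the space
$$\Ext^1_{\Lambda'}(V,V)\simeq A^{op}\otimes\Ext^1_C(K,K)$$
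is concentrated in $\ell_A$-degree $-1$, whereas $\ell_A(-ix_B)\geq0$ for $i\geq1$. Lemma~\ref{induced} gives $V\simeq W\otimes C$ for a graded $B$-module $W$. We obtain isomorphisms of graded algebras
$$A^{op}\simeq\sEnd_\Lambda(A\otimes K)\simeq\sEnd_{\Lambda'}(V)\simeq\sEnd_B(W)\otimes C,$$
where $X$ has degree $x_B$ in the last term. So $A=A'\otimes K[Y]/Y^m$, with $A'$ a graded subalgebra and $Y$ homogeneous of degree $x_B$. Exchanging the roles of the two variables, we find that
$$\Lambda=\big(A'\otimes K[X]/X^m\big)\otimes K[Y]/Y^m$$
is another graded decomposition of $\Lambda$. Its first factor is again isomorphic to $A$ as an ungraded algebra. It has a degree form by Proposition~\ref{torus}(2), and this form takes the value $1$ on $x_B$. We use this decomposition in place of the original one.

\smallskip
\emph{Step 2. We have $x_A=x_B$.}
The torus $T$ of the previous proof stabilises $J(A)$ and acts trivially on $A/J(A)\simeq K^n$. Hence there is a complete set of orthogonal primitive idempotents $e_1,\dots,e_n$ of degree $0$ in $A$. Let $S_1,\dots,S_n$ be the corresponding simple modules, placed in degree $0$. None of them is projective, since $A$ is indecomposable, selfinjective and not simple.

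Put $U_i=F(S_i\otimes C)$. The space $\Ext^1_{\Lambda'}(U_i,U_i)\simeq\Ext^1_A(S_i,S_i)\otimes C$ lies in nonnegative $\ell_A$-degrees, whereas $\ell_A(-jx_B)<0$ for $j\geq1$. By Lemma~\ref{induced}, we have $U_i\simeq W_i\otimes C$ in $\sgr\Lambda'$, where $W_i$ is a graded $B$-module without projective summands. Thus
\begin{equation}\label{compare}
\tExt^k_A(S_i,S_j)\otimes C\simeq\tExt^k_B(W_i,W_j)\otimes C
\end{equation}
as graded vector spaces, with $X$ of degree $x_A$ on the left and $x_B$ on the right.

Take $k=0$ and $i=j$. As $\sEnd_A(S_i)=K$, a comparison of dimensions gives $\sEnd_B(W_i)=K$. A comparison of degrees then gives
$$\{0,x_A,\dots,(m-1)x_A\}=\{0,x_B,\dots,(m-1)x_B\}.$$
Taking sums, we get $x_A=x_B$.

\smallskip
\emph{Step 3. Changing the grading of $A$.}
Since $\sEnd_B(W_i)=K$, the graded module $W_i$ is indecomposable. As $B$ lies in $\ell_B$-degree $0$, it follows that $W_i$ is concentrated in a single $\ell_B$-degree, say $n_i$. Hence $\Ext^1_B(W_i,W_j)$ is concentrated in $\ell_B$-degree $n_j-n_i$.

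Now $X$ has $\ell_B$-degree $1$ on both sides of \eqref{compare}. Comparing the smallest and the largest $\ell_B$-degrees for $k=1$, we see that $\Ext^1_A(S_i,S_j)$ is concentrated in $\ell_B$-degree $n_j-n_i$. Its dual $e_j(J(A)/J^2(A))e_i$ therefore lies in $\ell_B$-degree $n_i-n_j$. The idempotents $e_i$ and homogeneous lifts of bases of these spaces generate $A$. So the whole of $e_jAe_i$ lies in $\ell_B$-degree $n_i-n_j$.

Define $\Q$-gradings on homogeneous elements by
$$\ell_B\circ\deg\ \text{ on }\Lambda',\qquad
\ell_B\circ\deg-n_i\ \text{ on }Me_i,\qquad
\ell_B\circ\deg-n_i+n_j\ \text{ on }e_j\Lambda e_i.$$
These make $M$ a graded bimodule, and the new gradings of $\Lambda$ and $\Lambda'$ are the standard ones.
\end{proof}

From now on $\Lambda$ and $\Lambda'$ carry their standard gradings.

\begin{Notation}
For $r\in\Q$, let $\cP_B(r)$ be the thick subcategory of $\sgr\Lambda'$ generated by $B\otimes K(r)$. Define $\cP_A(r)$ in $\sgr\Lambda$ in the same way.
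\end{Notation}

Since $\Omega^2K=K(-m)$, the category $\cP_B(r)$ depends only on $r$ modulo $m\Z$. If $m=2$, then $\Omega K=K(-1)$, and it depends only on $r$ modulo $\Z$.

\begin{Lemma}\label{perfect}\
\begin{enumerate}
\item Each $\cP_B(r)$ is triangle equivalent to $K^b(\proj B)$.
\item Let $U\in\cP_B(r)$ and $V\in\cP_B(s)$. If $\sHom_{\Lambda'}(U,V)_0\neq0$ and $\Ext^1_{\Lambda'}(U,V)_{-1}\neq0$, then $\cP_B(r)=\cP_B(s)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Compose the functor $P\mapsto P\otimes K(r)$, from $K^b(\proj B)$ to the bounded derived category of graded $\Lambda'$-modules, with the canonical triangle functor from that category to $\sgr\Lambda'$ (cf.\ \cite{KV,Ristable}). By Lemma~\ref{kunneth} and \eqref{degrees}, the degree $0$ part of $\tExt^n_{\Lambda'}(B\otimes K,B\otimes K)$ is $B^{op}$ for $n=0$, and is zero otherwise. Our functor is thus bijective on $\Hom(B,B[n])$ for all $n$, and so it is fully faithful. Its essential image is thick because $K^b(\proj B)$ is idempotent complete. Hence this image is $\cP_B(r)$.

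(2) Again by Lemma~\ref{kunneth} and \eqref{degrees}, there are no nonzero morphisms from $\cP_B(r)$ to $\cP_B(s)$ unless $s-r\in\{0,-1\}+m\Z$. The hypotheses therefore imply that both $s-r$ and $s-1-r$ belong to this set. If $m\geq3$, this forces $s-r\in m\Z$. If $m=2$, it forces $s-r\in\Z$.
\end{proof}

The next lemma is a module theoretic form of the familiar computation of the cone of $X$ on a matrix factorisation of $X^m$.

\begin{Lemma}\label{recognition}
Let $V$ be an indecomposable nonprojective graded $\Lambda'$-module. Suppose that $\Omega^2V\simeq V(-m)$ in $\sgr\Lambda'$, and that $\sEnd_{\Lambda'}(V)_1=0$. Then $V\in\cP_B(r)$ for some $r\in\Q$.
\end{Lemma}

\begin{proof}
Each homogeneous component $V_j$ is a $B$-module, and restriction to $B$ gives stable isomorphisms $\Omega_B^2V_j\simeq V_{j-m}$. If $V_j$ were not projective, then $V_{j-m},V_{j-2m},\dots$ would all be nonzero. So every $V_j$ is a projective $B$-module.

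Let $\xi:V\to V(1)$ be the action of $X$, and let $\mu:V\otimes C\to V$ be the multiplication map, where $X$ acts on the second factor of $V\otimes C$. Consider the pullback
$$E=\{(v,w)\in V\oplus(V\otimes C)(1)\mid\xi v=\mu(w)\}.$$
By hypothesis $\xi$ factors through a projective module, so it lifts along the surjection $\mu$. Hence the projection $E\to V$ splits, and $V$ is a direct summand of $E$.

For $v\in V$, define two elements of $E$ by
$$v'=(v,\xi v\otimes1),\qquad v''=(v,v\otimes X).$$
The maps $v\mapsto v'$ and $v\mapsto v''$ are $B$-linear of degree $0$. Since $X^iv''=(\xi^iv,v\otimes X^{i+1})$, every element of $E$ can be written uniquely as $v'+\sum_{i=0}^{m-2}X^iv_i''$ with $v,v_i\in V$. Furthermore
$$Xv'=(\xi v)''\qquad\text{and}\qquad X^{m-1}v''=(\xi^{m-1}v)'.$$
It follows that $E$ is the direct sum, over the cosets $c\in\Q/m\Z$, of the graded submodules
$$E^c=\bigoplus_{j\in c}\Big(V_j'\oplus\bigoplus_{i=0}^{m-2}X^iV_{j+1}''\Big).$$
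Being indecomposable, $V$ is a direct summand of one of them.

In $E^c$ the term $V_j'$ has degree $j$, and the terms $X^iV''_{j+1}$ have degrees $j+1,\dots,j+m-1$. Regard the $V_j$ as projective $B$-modules placed in degree $0$. Truncation by degree gives a finite filtration of $E^c$ with quotients
$$V_j\otimes K(-j)\quad\text{and}\quad V_{j+1}\otimes(C/X^{m-1})(-j-1)=V_{j+1}\otimes\Omega K(-j),\qquad j\in c.$$
All these lie in the same category $\cP_B(-j)$. So this category contains $E^c$, and hence $V$.
\end{proof}

\begin{Prop}\label{gradedcase}
If there is a triangle equivalence $F:\sgr\Lambda\to\sgr\Lambda'$ commuting with the shifts, then $A$ and $B$ are derived equivalent.
\end{Prop}

\begin{proof}
Write $A=P_1\oplus\dots\oplus P_n$ with $P_i$ indecomposable projective. Let $V_i$ be $F(P_i\otimes K)$ with its projective summands removed. By Lemma~\ref{kunneth}, the algebra $\sEnd_{\Lambda'}(V_i)\simeq\operatorname{End}_A(P_i)$ is local and concentrated in degree $0$. Also $\Omega^2V_i\simeq V_i(-m)$. Lemma~\ref{recognition} shows that $V_i\in\cP_B(r_i)$ for some $r_i$.

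If $\Hom_A(P_i,P_j)\neq0$, then the pair $(V_i,V_j)$ satisfies the hypotheses of Lemma~\ref{perfect}(2), by Lemma~\ref{kunneth} and \eqref{degrees}. As $A$ is indecomposable, the categories $\cP_B(r_i)$ are therefore all equal. So $F(\cP_A(0))\subseteq\cP_B(r)$ for some $r$.

The same argument, applied to $F^{-1}$, gives $F^{-1}(\cP_B(r))\subseteq\cP_A(s)$ for some $s$. Then $A\otimes K$ lies in both $\cP_A(0)$ and $\cP_A(s)$, and Lemma~\ref{perfect}(2) for $A$ gives $\cP_A(s)=\cP_A(0)$. Thus $F$ restricts to an equivalence $\cP_A(0)\simeq\cP_B(r)$. We conclude by Lemma~\ref{perfect}(1) and Theorem~\ref{rickard}.
\end{proof}

By a \emph{truncated polynomial algebra} we mean an algebra $K[X_1,\dots,X_n]/(X_1^{m_1},\dots,X_n^{m_n})$ with $n\geq1$ and all $m_i\geq2$.

\begin{Theorem}\label{main}
Let $A$ and $B$ be selfinjective algebras over an algebraically closed field $K$, and let $D$ be a truncated polynomial algebra. The following are equivalent.
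\begin{enumerate}
\item $A$ and $B$ are derived equivalent.
\item $A\otimes D$ and $B\otimes D$ are derived equivalent.
\item $A\otimes D$ and $B\otimes D$ are stably equivalent of Morita type.
\item $A\otimes D'$ and $B\otimes D'$ are stably equivalent of Morita type for every selfinjective algebra $D'$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Theorem~\ref{rickard} gives $(1)\Rightarrow(2)\Rightarrow(3)$ and $(1)\Rightarrow(4)$, and $(4)\Rightarrow(3)$ is clear. Assume (3).

Suppose first that $D=C$. The indecomposable direct factors of $A\otimes C$ are the algebras $A_i\otimes C$, where $A_i$ runs through those of $A$, and none of them is semisimple. By Theorem~\ref{liu} we may suppose that $A$ and $B$ are indecomposable. By Morita equivalence we may suppose that they are basic. If $A=B=K$, then (1) holds. Otherwise we may suppose, by symmetry, that $A\neq K$. Then (1) follows from Proposition~\ref{standard}, Lemma~\ref{gradedfunctor} and Proposition~\ref{gradedcase}.

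In general write $D=D_1\otimes K[X]/X^m$, where $D_1$ has one variable less. The case just treated shows that $A\otimes D_1$ and $B\otimes D_1$ are derived equivalent, and hence stably equivalent of Morita type. Induction on the number of variables completes the proof.
\end{proof}

\begin{Cor}\label{broue}
Let $K$ have characteristic $p>0$. Let $B$ be a block of a finite group $G$ over $K$, with Brauer correspondent $b$, and let $P$ be a nontrivial abelian $p$-group. Then $B$ and $b$ are derived equivalent if and only if the block $B\otimes KP$ of $G\times P$ is stably equivalent of Morita type to its Brauer correspondent. In particular the following assertions are equivalent.
\begin{enumerate}
\item Every block over $K$ with abelian defect groups is derived equivalent to its Brauer correspondent.
\item Every block over $K$ with abelian defect groups is stably equivalent of Morita type to its Brauer correspondent.
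\end{enumerate}
\end{Cor}

\begin{proof}
If $Q$ is a defect group of $B$, then $B\otimes KP$ has defect group $Q\times P$ and Brauer correspondent $b\otimes KP$. As $KP$ is a truncated polynomial algebra, Theorem~\ref{main} applies.
\end{proof}

\begin{Rem}
For splendid stable equivalences, the passage to derived equivalences between local blocks is provided by the Brauer construction; see Rouquier \cite{Rouquierblocks}. Corollary~\ref{broue} makes no assumption on the bimodules, and does not assert that the resulting derived equivalence is splendid.
\end{Rem}

\section{The Examples}\label{examples}

Let $K$ have characteristic $p>0$, and let $G$ be one of the groups
\begin{itemize}
\item $PSU(3,q)$, where $q=p^r\geq3$;
\item $Sz(q)$, where $p=2$ and $q=2^{2n+1}\geq8$;
\item ${}^2G_2(q)$, where $p=3$ and $q=3^{2n+1}\geq27$.
\end{itemize}
Let $N$ be the normaliser of a Sylow $p$-subgroup $S$ of $G$. The principal block $B$ of $KG$ contains all the irreducible characters except the Steinberg character \cite{Humphreys}. Since $C_N(S)\leq S$, the algebra $KN$ is indecomposable, and so the Brauer correspondent of $B$ is $b=KN$. Distinct Sylow $p$-subgroups of $G$ intersect trivially. Hence restriction and induction give a stable equivalence of Morita type between $B$ and $b$ (cf.\ \cite[Section 2]{BZ}).

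For the Suzuki groups it is well known that the two blocks are not derived equivalent over a complete discrete valuation ring of characteristic $0$; see Cliff \cite{Cliff} and Robinson \cite{Robinson}. We need this over $K$, and include a short argument with Cartan matrices.

\begin{Lemma}\label{suzuki}
If $G=Sz(q)$, then $B$ and $b$ are not derived equivalent.
\end{Lemma}

\begin{proof}
A derived equivalence induces an isometry between the Grothendieck groups of projective modules, for the form $\dim_K\Hom(-,-)$. For a block, this lattice is the lattice of those generalised characters of the block which vanish on the $2$-singular elements. Its vectors of norm $2$ are of the form $\pm\chi\pm\chi'$, with $\chi\neq\chi'$ irreducible. We compare the ranks of the sublattices spanned by these vectors.

The group $N$ is a Frobenius group with kernel $S$ and cyclic complement of order $q-1$. Its $2$-singular elements lie in $S$, so the differences of the $q-1$ linear characters of $N/S$ vanish on them. The rank for $b$ is therefore at least $q-2$.

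The group $G$ has three $2$-singular classes. Put $\rho=\sqrt{2q}$. By \cite{Suzuki}, the irreducible characters of $B$ take the following values on these classes.
$$\begin{array}{c|c}
\text{number of characters}&\text{values}\\\hline
q/2&(1,\,1,\,1)\\
(q+\rho)/4&(\rho-1,\,-1,\,-1)\\
(q-\rho)/4&(-\rho-1,\,-1,\,-1)\\
1&\frac\rho2(-1,\,\sqrt{-1},\,-\sqrt{-1})\\
1&\frac\rho2(-1,\,-\sqrt{-1},\,\sqrt{-1})
\end{array}$$
No two rows agree up to sign, and no row is zero. So the vectors of norm $2$ are the differences of two characters from the same row. They span a lattice of rank $q-3$.
\end{proof}

\begin{Theorem}\label{counterexamples}
For each of the groups $G$ above, the symmetric algebras $B$ and $b$ are stably equivalent of Morita type, but for no truncated polynomial algebra $D$ are $B\otimes D$ and $b\otimes D$ stably equivalent of Morita type. In particular this holds for $G=PSU(3,p^r)$ and $D=K[X]/X^m$, for all $p^r\geq3$ and all $m\geq2$.
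\end{Theorem}

\begin{proof}
By Theorem~\ref{main}, it suffices to show that $B$ and $b$ are not derived equivalent. For $Sz(q)$ this is Lemma~\ref{suzuki}. In the other two cases the centres of $B$ and $b$ are not isomorphic. This is proved in \cite{BS} for ${}^2G_2(q)$, and in Corollary~\ref{conjecture} below for $PSU(3,q)$. As the centre is a derived invariant \cite{Morita}, the result follows.
\end{proof}

\begin{Rem}
For $G=Sz(q)$, the centres of $B\otimes D$ and $b\otimes D$ are isomorphic for every $D$, because $Z(B)\simeq Z(b)$ by \cite{Cliff}. These examples are thus beyond the reach of the method of \cite{BZ}.
\end{Rem}

\section{The centre of the principal $p$-block of $PSU(3,p^r)$}\label{centre}

In this section $K$ has characteristic $p$, and $G=PSU(3,q)$ with $q=p^r\geq3$. As before, $B$ is the principal block of $KG$, and $b$ is its Brauer correspondent. Let $\cO$ be a complete discrete valuation ring of characteristic $0$, with residue field $K$, which contains the $|G|$-th roots of unity. Congruences written without a modulus are taken modulo the maximal ideal of $\cO$.

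\begin{Notation}
Put $\gamma=\gcd(3,q+1)$ and
$$H=\{x\in\F_{q^2}\mid x^{q+1}=1\}\big/\{x\in\F_{q^2}\mid x^\gamma=1\}.$$
This is a cyclic group of order $h=(q+1)/\gamma$, which is prime to $p$. We write $\widehat H=\Hom(H,\cO^\times)$.
\end{Notation}

We take the following data from the character table of $G$, due to Simpson and Frame \cite{SF} (see also \cite{Geck}). The group has order $q^3(q^3+1)(q^2-1)/\gamma$, and it has $(q^2+q)/\gamma+\gamma+1$ conjugacy classes. The nontrivial classes of size not divisible by $q^3$ are
\begin{itemize}
\item the class of a transvection $t$, of size $(q-1)(q^3+1)$;
\item $\gamma$ classes of regular unipotent elements $u$, each of size $q(q^2-1)(q^3+1)/\gamma$;
\item for $1\neq x\in H$, the class of a semisimple element $d_x$ with eigenvalues $x,x,x^{-2}$, of size $q^2(q^2-q+1)$;
\item for $1\neq x\in H$, the class of a $p$-singular element $t_x$ with semisimple part $d_x$, of size $q^2(q-1)(q^3+1)$.
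\end{itemize}
The irreducible characters of degree prime to $p$ take the following values. The last row occurs only if $\gamma=3$.
$$\begin{array}{c|c|c}
\chi(1)&\chi(t)&\chi(u)\\\hline
1&1&1\\
q^2-q+1&1-q&1\\
q^3+1&1&1\\
(q+1)^2(q-1)&-q-1&-1\\
(q-1)(q^2-q+1)&2q-1&-1\\
(q-1)(q^2-q+1)/3&(2q-1)/3&(2q-1)/3\ \text{ or }\ -(q+1)/3
\end{array}$$
There are $h$ further irreducible characters in $B$. One of them has degree $q^2-q$, and we denote its \emph{negative} by $\psi_1$. The others are the characters $\psi_\lambda$, for $1\neq\lambda\in\widehat H$, of degree $q(q^2-q+1)$. Let $s$ be a nontrivial element of a cyclic maximal torus of order $(q^2-q+1)/\gamma$. Such an element exists because $q\geq3$. We have
$$\begin{array}{c|c|c|c|c|c|c}
&1&t&u&d_x&t_x&s\\\hline
\psi_1&q-q^2&q&0&q-1&-1&1\\
\psi_\lambda&q(q^2-q+1)&q&0&(q-1)\lambda(x)+q\lambda(x)^{-2}&-\lambda(x)&0
\end{array}$$

\begin{Notation}
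For $g\in G$, let $g^G$ be the conjugacy class of $g$, let $g^+$ be the class sum, and put $\tilde g=g^+-|g^G|\cdot 1$. For a generalised character $\chi$, put
$$a_\chi(g)=\frac{|g^G|\,(\chi(g)-\chi(1))}{q^2},\qquad\chi^\circ=\sum_{g\in G}\chi(g^{-1})g.$$
For $\lambda\in\widehat H$, we abbreviate $a_{\psi_\lambda}$ to $a_\lambda$, and we denote by $z_\lambda$ the image of $\psi_\lambda^\circ$ in $Z(KG)$.
\end{Notation}

\begin{Lemma}\label{values}\
\begin{enumerate}
\item For all $\chi\in\Irr(B)$ and all $g\in G$ we have $a_\chi(g)\in\cO$.
\item For all $\lambda\in\widehat H$ and $1\neq x\in H$ we have $a_\lambda(t)\equiv-1$ and $a_\lambda(d_x)\equiv-\lambda(x)$.
\item The elements $z_\lambda$, for $\lambda\in\widehat H$, are linearly independent over $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) This is clear if $g=1$ or if $q^2$ divides $|g^G|$. There remain $g=t$ and $g=u$. The two tables show that $\chi(t)-\chi(1)\in q^2\cO$ and $\chi(u)-\chi(1)\in q\cO$. Moreover $q$ divides $|u^G|$.

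(2) The quotient $(\psi_\lambda(t)-\psi_\lambda(1))/q^2$ is $1$ or $1-q$, and $|t^G|\equiv-1$. Also $|d_x^G|/q^2\equiv1$ and $\psi_\lambda(d_x)-\psi_\lambda(1)\equiv-\lambda(x)$.

(3) Suppose that $\sum_\lambda c_\lambda z_\lambda=0$. The coefficient of $s^{-1}$ gives $c_1=0$. The coefficients of the $t_x^{-1}$ show that the function $\sum_\lambda c_\lambda\lambda:H\to K$ vanishes outside the identity. As $p\nmid h$, Fourier inversion on $H$ implies that all the $c_\lambda$ are equal. So they are all zero.
\end{proof}

\begin{Prop}\label{products}
Let $e$ be the identity of $B$. For $g_1,g_2,g_3\in G$ we have, in $Z(KG)$,
$$\tilde g_1\tilde g_2e=-\gamma\sum_{\lambda\in\widehat H}a_\lambda(g_1)a_\lambda(g_2)z_\lambda\qquad\text{and}\qquad\tilde g_1\tilde g_2\tilde g_3e=0.$$
\end{Prop}

\begin{proof}
The central character of $\chi\in\Irr(B)$ takes the value $q^2a_\chi(g)/\chi(1)$ on $\tilde g$, and the corresponding central idempotent is $\chi(1)\chi^\circ/|G|$. Denoting the lift of $e$ to $\cO G$ by the same letter, we get
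$$\tilde g_1\cdots\tilde g_ne=\frac{q^3}{|G|}\sum_{\chi\in\Irr(B)}\frac{q^{2n-3}}{\chi(1)^{n-1}}\,a_\chi(g_1)\cdots a_\chi(g_n)\,\chi^\circ.$$
Here $q^3/|G|\equiv-\gamma$, the $a_\chi(g_i)$ lie in $\cO$, and the $p$-part of $\chi(1)$ is $1$ or $q$. For $n=3$ every term reduces to zero. For $n=2$ the terms with $p\nmid\chi(1)$ reduce to zero. The other terms are unchanged if $\chi$ is replaced by $-\chi$, and $q/\psi_\lambda(1)\equiv1$ for every $\lambda$. This gives the first formula.
\end{proof}

\begin{Theorem}\label{centreB}
Let $q=p^r\geq3$, and put $h=(q+1)/\gamma$ and $k=(q^2-q-2)/\gamma+\gamma-1$. Then
$$Z(B)\simeq K[Y_1,\dots,Y_h,Z_1,\dots,Z_k]/I,$$
where $I$ is generated by the elements $Y_i^3$, by the $Y_iY_j$ with $i\neq j$, and by all the products $Y_iZ_j$ and $Z_iZ_j$. The elements $z_\lambda$ form a basis of $J^2(Z(B))$, and $J^3(Z(B))=0$.
\end{Theorem}

\begin{proof}
Let $g$ run through representatives of the nontrivial classes of $G$. The elements $\tilde g$ form a basis of the kernel $L$ of the augmentation $Z(KG)\to K$, and $J:=J(Z(B))=Le$. Define a linear map $a:L\to K^{\widehat H}$ by $a(\tilde g)=(a_\lambda(g))_\lambda$. By Proposition~\ref{products}, we have $J^3=0$ and
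$$(we)(w'e)=-\gamma\sum_{\lambda}a(w)_\lambda\,a(w')_\lambda\,z_\lambda\qquad\text{for all }w,w'\in L.$$

By Lemma~\ref{values}(2), the images under $a$ of $\tilde t$ and of the $\tilde d_x$ are, up to sign, the columns of the character table of $H$. This table is invertible over $K$, so $a$ is surjective. Choose elements $w_\lambda\in L$ mapping to the standard basis of $K^{\widehat H}$, and put $y_\lambda=w_\lambda e$. Then
$$y_\lambda^2=-\gamma z_\lambda\qquad\text{and}\qquad y_\lambda y_\mu=0\quad\text{for }\lambda\neq\mu.$$
As $\gamma\neq0$ in $K$, Lemma~\ref{values}(3) shows that the $z_\lambda$ form a basis of $J^2$.

Let $R$ be the annihilator of $J$ in $J$. It contains $(\ker a)e$ and $J^2$, but no nontrivial linear combination of the $y_\lambda$. Hence $J=\bigoplus_\lambda Ky_\lambda\oplus R$. As $\dim_KZ(B)=(q^2+q)/\gamma+\gamma$, a complement of $J^2$ in $R$ has dimension
$$(q^2+q)/\gamma+\gamma-1-2h=k.$$
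Send the $Y_i$ to the $y_\lambda$, and the $Z_j$ to a basis of such a complement. This defines a surjective homomorphism from the stated algebra onto $Z(B)$. Both algebras have dimension $1+2h+k$, so it is an isomorphism.
\end{proof}

\begin{Cor}\label{conjecture}
For every prime power $q=p^r\geq3$,
$$\dim_KJ^2(Z(B))=\frac{q+1}{\gamma}=1+\dim_KJ^2(Z(b)).$$
In particular $Z(B)\not\simeq Z(b)$.
\end{Cor}

\begin{proof}
The first equality follows from Theorem~\ref{centreB}. The second is due to Bouc and Zimmermann, who prove in \cite[Theorem 41]{BZ} that $J^2(Z(KN))$ has dimension $(q+1)/\gamma-1$.
\end{proof}

\end{document}
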